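\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb{R}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\F{{\mathcal{F}}}
\newcommand\EF{{\mathbf{E}_{\mathcal F}}}
\newcommand\T{{\mathcal{T}}}
\newcommand\eps{{\varepsilon}}
\newcommand\ii{{\mathrm{i}}}
\newcommand\msc{{\mathfrak{m}}}
\newcommand\dtv{{d_{\mathrm{TV}}}}
\newcommand\tr{\operatorname{trace}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\condone{{{\bf C1}}}
\newcommand\conds{{{\bf S}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Random matrices: Eigenvectors are Haar in total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

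\begin{abstract}
We show that any $n^{1/3-\eps}$ eigenvectors of a real symmetric Wigner matrix with smooth entries, taken with all $n$ of their coefficients, are asymptotically Haar distributed in total variation. No moment matching is assumed. A $k\times k$ minor of the eigenvector matrix can be coupled with independent gaussians in the maximum norm when $k\le n^{1-\eps}$. For identically distributed entries it is asymptotically gaussian in total variation when $k\le n^{1/2-\eps}$. The last two exponents are optimal, so for such ensembles this proves a conjecture of Tao and Vu up to the factor $n^\eps$. The best previous range was $k\le n^{1/6-\eps}$, for smooth test functions or the Kolmogorov distance. We also remove the moment matching from the theorem of Tao and Vu for non-smooth entries that stay away from two-point laws.
\end{abstract}

\maketitle

\section{Introduction}

Let $M_n$ be a random real symmetric $n\times n$ matrix, with eigenvalues
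$$\lambda_1(M_n)\le\ldots\le\lambda_n(M_n)$$
and orthonormal eigenvectors $u_1(M_n),\ldots,u_n(M_n)\in\R^n$. The $p^{\rm th}$ coefficient of $u_i$ is denoted $u_{i,p}$. To fix the law of the eigenvectors, we choose them measurably and then multiply each by an independent uniform sign. For subsets $I,S$ of $[n]:=\{1,\ldots,n\}$ we put
$$\lambda_I:=(\lambda_i)_{i\in I},\qquad V_{S,I}:=(u_{i,p})_{p\in S,\,i\in I},\qquad V_I:=V_{[n],I}.$$
If $|I|=k$, then $V_I$ is an orthonormal $k$-frame in $\R^n$. We write $W$ for a uniformly (Haar) distributed $k$-frame independent of $M_n$, and $W_S$ for its rows in $S$. The question studied here is how large $S$ and $I$ can be before $V_{S,I}$ can be told apart from $W_S$.

{\it Notations.} All statements are for sufficiently large $n$. Both $X\ll Y$ and $X=O(Y)$ mean $|X|\le CY$ with $C$ independent of $n$. An event holds \emph{with overwhelming probability} if it fails with probability $O_C(n^{-C})$ for every $C$. We use $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $\|\cdot\|_\infty$ for the largest absolute value of an entry, and $\dtv$ for the total variation distance between laws. Finally, $G_{S,I}$ is a matrix of independent $N(0,1)$ variables indexed by $S\times I$.

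\begin{definition}[Wigner matrices]
A \emph{Wigner matrix} is a real symmetric matrix $M_n=(\xi_{pq})$ whose entries with $p\le q$ are independent and centered, with variance $1$ for $p<q$ and a fixed variance $\sigma^2>0$ for $p=q$. It is \emph{identically distributed} if the off-diagonal entries share one law and the diagonal entries share another.

It obeys \emph{Condition \condone\ with constant $C_0$} if $\E|\xi_{pq}|^{C_0}=O(1)$. It obeys \emph{Condition \conds} if each $\xi_{pq}$ has a density $e^{-U}$, where $U=U_{pq}$ is smooth and
\begin{equation}\label{smooth}
|U^{(j)}(x)|\le C_j(1+|x|)^{C_j}\quad(j\ge1),\qquad xU'(x)\ge|x|^{c}\quad(|x|\ge C),
\end{equation}
with positive constants $c,C,C_j$ independent of $p,q,n$.
\end{definition}

For instance, \eqref{smooth} holds for the sum of a bounded variable and an independent gaussian of any fixed positive variance. It also holds when $U$ is a polynomial.

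The Gaussian orthogonal ensemble (GOE) is the case of gaussian entries with $\sigma^2=2$. There $V_I$ has exactly the law of $W$ and is independent of the spectrum. The minors of $W$ are well understood.

\begin{theorem}[\cite{Jiang}, \cite{JM}, \cite{Stewart}]\label{haar}
Let $|S|=m$ and $|I|=k$.
\begin{enumerate}
\item[(i)] If $mk=o(n)$, then $\dtv(\sqrt n W_S,G_{S,I})=o(1)$. This fails when $m=k$ is of order $\sqrt n$.
\item[(ii)] If $m=k=o(n/\log n)$, there is a coupling in which $\|\sqrt nW_S-G_{S,I}\|_\infty\to0$ in probability.
\end{enumerate}
\end{theorem}

Tao and Vu \cite[Theorem 7]{TV} considered $k\times k$ minors for Wigner matrices that match GOE to order four off the diagonal and to order two on it. They obtained a version of (i) for smooth test functions when $k=O(n^\delta)$, with $\delta$ small and unspecified, and they obtained (ii) when $k=O(1)$. They conjectured that the GOE statements, for $k=o(\sqrt n)$ and $k=o(n/\log n)$ respectively, hold without moment matching. For total variation some regularity is needed, since a discrete ensemble has discrete eigenvectors.

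\subsection{Main results}

The first result compares the eigenvectors directly with Haar measure.

\begin{theorem}[Total variation]\label{tv}
Let $M_n$ be a Wigner matrix obeying Condition \conds, and fix $\eps>0$. Let $|S|=m\ge1$ and $|I|=k$ with $1\le k\le\sqrt n$. Assume that $S=[n]$, or that $M_n$ is identically distributed. Then
$$\dtv\big((\lambda_I,V_{S,I}),(\lambda_I,W_S)\big)\le n^{\eps}\,\frac{\sqrt{mk^3}}{n},$$
uniformly in $S$ and $I$.
\end{theorem}

The indices in $I$ may lie anywhere in the spectrum. Together with Theorem \ref{haar}(i), this gives the following.

\begin{corollary}\label{cor}
Let $M_n$ obey Condition \conds, and fix $\eps>0$.
\begin{enumerate}
\item[(i)] (Whole eigenvectors) If $k\le n^{1/3-\eps}$, then $\dtv(V_I,W)=o(1)$. A single eigenvector is within $n^{-1/2+\eps}$ of the uniform law on the sphere.
\item[(ii)] (Minors) If $M_n$ is identically distributed, $k\le\sqrt n$ and $mk\le n^{1-\eps}$, then $\dtv(\sqrt nV_{S,I},G_{S,I})=o(1)$. This covers $m=k\le n^{1/2-\eps}$.
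\end{enumerate}
\end{corollary}

By (i), every measurable statistic of $n^{1/3-\eps}$ eigenvectors has the same asymptotic law as for GOE. In the maximum norm one can treat much larger minors.

\begin{theorem}[Coupling of large minors]\label{coupling}
Let $M_n$ be a Wigner matrix obeying Condition \conds, fix $0<\eps<1$, and let $|S|=|I|=k\le n^{1-\eps}$. There is a coupling in which
$$\|\sqrt nV_{S,I}-G_{S,I}\|_\infty\le n^{-\eps/40}$$
with probability $1-O(n^{-\eps/40})$, uniformly in $S$ and $I$.
\end{theorem}

Both theorems reduce to ensembles with a small gaussian component.

\begin{definition}[Divisible ensembles]\label{div}
Fix $\tau>0$ and put $t:=n^{-\tau}$. A \emph{$\tau$-divisible ensemble} is a matrix
$$H=A+\sqrt{t/n}\,Z,$$
where $Z$ is drawn from GOE and $\zeta=\sqrt nA$ is an independent Wigner matrix. The diagonal variance of $\zeta$ may depend on $n$ but must be comparable to $1$. The density of each $\zeta_{pq}$ must lie within a factor $2$ of a density obeying \eqref{smooth}, with uniform constants.
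\end{definition}

For an antisymmetric matrix $\Theta$ and a function $\phi$ of a frame, let $\partial_\Theta\phi(V):=\frac{d}{ds}\phi(e^{s\Theta}V)|_{s=0}$. The technical core of the paper is the following estimate, from which Theorem \ref{tv} is deduced in Section \ref{tv-sec}.

\begin{theorem}[Fisher information bound]\label{fisher}
There is an absolute constant $C$ such that the following holds for all sufficiently small $\tau>0$. Let $H$ be $\tau$-divisible and let $|I|=k$ with $1\le k\le\sqrt n$. Then there is an antisymmetric matrix $\Xi$, which is a function of $(\lambda_I,V_I)=(\lambda_I(H),V_I(H))$, such that
\begin{equation}\label{score}
\E\,\partial_\Theta\phi(\lambda_I,V_I)=\E\,\phi(\lambda_I,V_I)\tr(\Theta\Xi)
\end{equation}
for all antisymmetric $\Theta$ and smooth compactly supported $\phi$, and
$$\E\|\Xi\|_F^2\le t^{-C}k^3.$$
\end{theorem}

Let us compare these results with earlier ones. Knowles and Yin \cite{KY} proved a comparison theorem close to that of \cite{TV}. For a bounded number of coefficients, the moment matching was removed by Bourgade and Yau \cite{BY} and by Marcinek and Yau \cite{MY}. Gumbel laws for the largest coefficient were obtained in \cite{BBS}, \cite{Osman}, \cite{BL}.

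The closest work is that of Benigni and Lopatto \cite{BL}. For smooth entries they prove gaussianity of $m\times k$ minors, against smooth test functions and in Kolmogorov distance, when $km^2\le n^{1/2-\eps}$. This allows square minors of side $n^{1/6-\eps}$, or $n^{1/4-\eps}$ coefficients of one eigenvector. Here the side becomes $n^{1/2-\eps}$ in total variation and $n^{1-\eps}$ in the maximum norm, and all $n$ coefficients of an eigenvector are covered. Their setting is wider in other respects: it allows a variance profile and complex entries, and it replaces the second condition in \eqref{smooth} by moment bounds.

As an application we return to entries that need not be smooth.

\begin{theorem}[Non-smooth entries]\label{rough}
There are absolute constants $\delta,C_0>0$ with the following property. Let $M_n$ be a Wigner matrix obeying Condition \condone\ with constant $C_0$, and suppose that for some fixed $c>0$,
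\begin{equation}\label{nondeg}
\E\xi_{pq}^4-(\E\xi_{pq}^3)^2-1\ge c\qquad(p<q).
\end{equation}
If $|S|=|I|=k=O(n^\delta)$, there is a coupling in which $\|\sqrt nV_{S,I}-G_{S,I}\|_\infty\le n^{-10\delta}$ with probability $1-O(n^{-\delta})$.
\end{theorem}

The left side of \eqref{nondeg} is always non-negative and vanishes only for two-point laws. It equals $2$ under the matching hypothesis of \cite{TV}. The conclusion gives $\E F(\sqrt nV_{S,I})-\E F(G_{S,I})=o(1)$ for bounded $F$ with Lipschitz constant $O(n^\delta)$. It also passes to the normalization $u_{i,1}>0$: include $1$ in $S$, and note that with probability $1-o(1)$ no entry of that gaussian row is as small as $n^{-10\delta}$. Thus Theorem \ref{rough} contains both parts of the real case of \cite[Theorem 7]{TV}.

\begin{remark}
The conjecture of \cite{TV} is not settled here in every respect. We lose a factor $n^\eps$ in both ranges, we treat only real matrices, and Bernoulli entries are not covered. We make no claim that the exponent $1/3$ is optimal.
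\end{remark}

\begin{remark}
The rate $n^{-1/2+\eps}$ for one eigenvector is optimal up to $\eps$ (see \cite{BL} for a related lower bound). Suppose that the off-diagonal entries have a fixed third moment $m_3\ne0$, and let $e:=n^{-1/2}(1,\ldots,1)$. Then
$$\E\sum_i\Big(\frac{\lambda_i}{\sqrt n}\Big)^3\Big(\langle e,u_i\rangle^2-\frac1n\Big)=n^{-5/2}\sum_{p\ne q}\E(M_n^3)_{pq}=m_3\frac{n-1}{n^{3/2}}.$$
With overwhelming probability $n\langle e,u_i\rangle^2\le n^{o(1)}$ \cite{BEKYY}. By rigidity \cite{EYY}, replacing the eigenvalues by their classical locations therefore costs $n^{-1+o(1)}$. Hence $|\E\, n\langle e,u_i\rangle^2-1|\gg n^{-1/2}$ for some $i$, and this $u_i$ is at distance at least $n^{-1/2-o(1)}$ from uniform.
\end{remark}

\section{Proof of Theorem \ref{tv}}\label{tv-sec}

A density $f$ obeying \eqref{smooth} is comparable to $1$ on bounded intervals. It satisfies $|f^{(j)}(x)|\ll_j(1+|x|)^{O_j(1)}f(x)$ and
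\begin{equation}\label{tail}
f(y)\ll f(x)e^{-(|y|^c-|x|^c)/c}\qquad\text{if }0\le x\le y\text{ or }y\le x\le0.
\end{equation}
We first create a gaussian component by the reverse heat flow method of \cite{EPRSY}.

\begin{lemma}[Reverse heat flow]\label{heat}
Let $M_n$ obey Condition \conds, and fix $\tau>0$. There is a $\tau$-divisible ensemble $H$ with $\dtv(\sqrt{(1+t)/n}\,M_n,H)\le n^{-2}$. If $M_n$ is identically distributed, so is $\zeta$.
\end{lemma}

\begin{proof}
Let $f$ be the density of $\sqrt{1+t}\,\xi_{pq}$. It obeys \eqref{smooth} with modified constants. Put $s:=t(1+\delta_{pq})$, $\ell:=\lceil5/\tau\rceil$ and $L:=\log^{2/c}n$. Take a smooth cutoff equal to $1$ on $[-L,L]$, supported in $[-2L,2L]$, and with bounded derivatives. Let $\theta$ be the multiple of it for which $\int\theta f=1$. Define
$$f_0:=f+\sum_{j=1}^{\ell}\frac{(-s/2)^j}{j!}(\theta f)^{(2j)}.$$
Then $|f_0-f|\le t(\log n)^{O_\tau(1)}f\le f/2$. Integrating by parts, $f_0$ is a centered probability density whose variance is that of $f$ minus $s$. Off the diagonal this variance is $1$. We give $\zeta_{pq}$ the density $f_0$.

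By \eqref{tail}, $f_0$ differs in $L^1$ from $f_s^*:=\sum_{j=0}^\ell\frac{(-s/2)^j}{j!}f^{(2j)}$ by $O(n^{-5})$. Moreover
$$\frac{d}{ds}\,e^{s\partial^2/2}f_s^*=\frac{(-s/2)^\ell}{2\,\ell!}\,e^{s\partial^2/2}f^{(2\ell+2)}.$$
Since the heat semigroup contracts $L^1$, we get $\|e^{s\partial^2/2}f_0-f\|_{L^1}\ll_\tau n^{-5}$. Now sum over the entries.
\end{proof}

By this lemma it suffices to prove the bound of Theorem \ref{tv} for $H$, with $t^{-O(1)}$ in place of $n^\eps$, and then take $\tau$ small.

Let $\Theta_{pq}:=e_pe_q^T-e_qe_p^T$. For a probability density $\rho$ with respect to Haar measure on frames, put $\mathcal I_{pq}(\rho):=\int(\partial_{\Theta_{pq}}\rho)^2/\rho$. The logarithmic Sobolev inequality on $SO(n)$ (see \cite[\S4.4]{AGZ}), applied to functions of the first $k$ columns, states that
\begin{equation}\label{lsi}
\int\rho\log\rho\ll\frac1n\sum_{p<q}\mathcal I_{pq}(\rho).
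\end{equation}
Take $\rho$ to be the conditional density of $V_I$ given $\lambda_I$. By \eqref{score}, $\partial_\Theta\rho=-\rho\tr(\Theta\Xi)$ in the weak sense for almost every $\lambda_I$. So $\mathcal I_{pq}(\rho)=4\E(\Xi_{pq}^2\mid\lambda_I)$.

Let $\bar\rho(V)$ be the average of $\rho(OV)$ over the orthogonal matrices $O$ that fix $e_p$ for all $p\in S$. The rows in $S$ have the same law under $\rho$ and $\bar\rho$, and $\mathcal I_{pq}(\bar\rho)=0$ if $p,q\notin S$. The sum of $\mathcal I_{pq}$ over the remaining pairs is a convex functional. It is invariant under these $O$, because conjugation by $O$ acts orthogonally on the span of the corresponding $\Theta_{pq}$. Hence it does not increase when $\rho$ is replaced by $\bar\rho$. Applying \eqref{lsi} and Pinsker's inequality to $\bar\rho$, and averaging over $\lambda_I$, we obtain
$$\dtv\big((\lambda_I,V_{S,I}),(\lambda_I,W_S)\big)^2\ll\frac1n\sum_{p\in S}\sum_{q=1}^n\E\,\Xi_{pq}^2.$$
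The double sum equals $\frac mn\E\|\Xi\|_F^2$. This is trivial if $S=[n]$, and follows from permutation symmetry in the identically distributed case. Theorem \ref{fisher} now bounds the right side by $t^{-C}mk^3/n^2$, as required. \qed

\section{Proof of the Fisher information bound}

\subsection{Heuristic discussion}

The law of $Z$ is rotation invariant, so only the non-gaussian part of $A$ contributes to $\Xi$. Integration by parts expresses this contribution through the variables $Z_{pq}^2-1$, weighted by functions $\psi_{pq}$ of the entries of $A$. We therefore need the second moments of $Z$ given $A$, $\lambda_I$ and $V_I$.

This conditioning fixes a fraction of about $2k/n$ of the degrees of freedom of $Z$. The rest is gaussian, but weighted by a product of $k$ characteristic polynomials. We never compute the expectation of that product. The weight is invariant under rotations of the complement of $V_I$, so the conditional mean is diagonal in a basis determined by $A$ and $V_I$, and the conditional covariance is almost diagonal. The surviving terms can be estimated one row at a time. As a function of one row, the weight is the absolute value of a polynomial of degree $2k$, and such a weight cannot make very unlikely events likely.

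One then expects the conditional mean of $Z_{pq}^2-1$ to be of size $k/n$. We also need square root cancellation when it is summed against $\psi_{pq}u_{i,q}$. This comes from a second symmetry, which flips the signs of the eigenvectors of $A$. The outcome is $\|\Xi u_i\|\lesssim k$ for each $i\in I$, which accounts for the bound $k^3$.

\subsection{Formal proof}

In this section and the next, $H$ is $\tau$-divisible with $\tau$ small, and $\lambda_j,u_j$ refer to $H$. We write $X\prec Y$ if $|X|\le t^{-C}Y$ with overwhelming probability, uniformly in all indices, for an \emph{absolute} constant $C$. All variables whose expectations we estimate have second moment $n^{O(1)}$. So if $Y\ge n^{-O(1)}$ is deterministic, the bound $X\prec Y$ passes to expectations and conditional expectations, by the Cauchy--Schwarz and Markov inequalities.

Let $a_1,\ldots,a_n$ be orthonormal eigenvectors of $A$. Let $r^2:=\sum_q\E H_{pq}^2=1+t+O(1/n)$, and let $\msc$ be the Stieltjes transform of the semicircle law on $[-2r,2r]$. Thus $r^2\msc^2+z\msc+1=0$ and $|\msc|\le1/r$. The only random matrix estimates we import are the following.

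\begin{proposition}[Local semicircle law]\label{local}
With overwhelming probability:
\begin{enumerate}
\item[(i)] $|(H-z)^{-1}_{pq}-\delta_{pq}\msc(z)|\le t^{-1}(n\eta)^{-1/2}$ for all $p,q$ and all $z=E+\ii\eta$ with $|E|\le4$ and $(nt)^{-1}\le\eta\le10$;
\item[(ii)] $\|H\|\le2r+n^{-1/2}$ and $\|A\|\le2+n^{-1/2}$;
\item[(iii)] each interval of length $1/n$ contains at most $1/t$ eigenvalues of $H$, and likewise for $A$;
\item[(iv)] $\|a_\alpha\|_\infty\le t^{-1}n^{-1/2}$ for all $\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{tail}, $H$ and $A$ are scalar multiples of generalized Wigner matrices with subexponential entries. Apply \cite[Theorems 2.1 and 2.2]{EYY}. Part (iv) follows from the bound given there on the diagonal resolvent entries of $A$.
\end{proof}

Write $V:=V_I$, $P:=VV^T$ and $Q:=1-P$. Let $\F$ be the $\sigma$-algebra generated by $(A,\lambda_I,V)$, and $\EF$ the conditional expectation.

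\medskip\noindent\textbf{A formula for $\Xi$.}
If $f_0$ is the density of $\zeta_{pq}$, define
$$\varphi(x):=\frac1{f_0(x)}\int_x^\infty yf_0(y)\,dy,\qquad \psi(x):=\frac1{f_0(x)}\int_x^\infty(\varphi(y)-1)f_0(y)\,dy,$$
the latter only for $p\ne q$. Both integrands have total integral zero. So \eqref{tail} gives $|\varphi(x)|,|\psi(x)|\ll(1+|x|)^3$ on both half-lines. Hence $\varphi_{pq}:=\varphi(\zeta_{pq})$ and $\psi_{pq}:=\psi(\zeta_{pq})$ are $\prec1$. For smooth compactly supported $h$ we have $\E\zeta_{pq}h(\zeta_{pq})=\E\varphi_{pq}h'(\zeta_{pq})$, and for $p\ne q$ this equals $\E h'(\zeta_{pq})+\E\psi_{pq}h''(\zeta_{pq})$.

Let $F$ be a smooth compactly supported function of $H$, and let $\partial_{pq}:=\partial/\partial\zeta_{pq}$. Using the rotation invariance of $Z$ and the identity $\tr([\Theta,\zeta]\zeta)=0$, we find
\begin{multline*}
\frac d{ds}\E F(e^{s\Theta}He^{-s\Theta})\Big|_{s=0}\\
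=\E\sum_{p<q}[\Theta,\zeta]_{pq}(\partial_{pq}F-\zeta_{pq}F)+\E\sum_p[\Theta,\zeta]_{pp}\big(\partial_{pp}F-\tfrac12\zeta_{pp}F\big).
\end{multline*}
Since $\Theta$ has zero diagonal, $[\Theta,\zeta]_{pq}$ does not involve $\zeta_{pq}$. The two parentheses may thus be replaced by $-\psi_{pq}\partial_{pq}^2F$ and $(1-\frac12\varphi_{pp})\partial_{pp}F$. On functions of $H$ we have $\partial_{pq}=t^{-1/2}\partial/\partial Z_{pq}$. Gaussian integration by parts therefore turns the right side into $\E F(H)\tr(\Theta[\zeta,N])$, where
$$N_{pq}:=-\frac{\psi_{pq}}{2t}(Z_{pq}^2-1)\quad(p\ne q),\qquad N_{pp}:=\frac{2-\varphi_{pp}}{4\sqrt t}Z_{pp}.$$
Once integrated in $s$, this identity extends to bounded measurable $F$. Apply it to the average of $\phi(\lambda_I,V)$ over the signs of the eigenvectors, which is smooth along conjugation orbits, and differentiate again. This gives \eqref{score} with
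$$\Xi:=\sqrt n\,\E\big([A,\bar N]\,\big|\,\lambda_I,V\big),\qquad\bar N:=\EF N.$$

\begin{proposition}[Main estimate]\label{key}
Let $p\in[n]$, $i\in I$ and $y\in\{u_i,Au_i\}$. Then
$$y_p\,\EF Z_{pp}\prec\frac kn\qquad\text{and}\qquad\sum_{q\ne p}\psi_{pq}\,y_q\,\EF(Z_{pq}^2-1)\prec\frac kn.$$
\end{proposition}

This implies Theorem \ref{fisher}. Indeed, it gives $\|\bar Nu_i\|,\|\bar NAu_i\|\prec k/\sqrt n$, so $\|\Xi u_i\|\prec k$ for $i\in I$. With $\rho$ as in Section \ref{tv-sec}, we have $\rho\tr(\Theta\Xi)=-\langle\nabla\rho,\Theta V\rangle$ almost everywhere. This vanishes whenever $\Theta V=0$, so $Q\Xi Q=0$. Hence $\|\Xi\|_F^2\le2\|\Xi V\|_F^2\prec k^3$.

The rest of the section proves Proposition \ref{key}. In the next two steps we also allow $k=0$.

\medskip\noindent\textbf{The conditional law.}
Let $H'$ and $B$ be the compressions of $H$ and $A$ to the range of $Q$. The eigenpairs of $H'$ are $(\lambda_j,u_j)$ with $j\notin I$. Since $(A,V)$ has a density, $B$ almost surely has simple spectrum. Let $(b_l,w_l)_{l\le n-k}$ be its eigenpairs, chosen $\F$-measurably, and put $\hat Z_{ll'}:=w_l^TZw_{l'}$. In this basis $H'=\operatorname{diag}(b_l)+\sqrt{t/n}\,\hat Z$.

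We use partial diagonalization, which was applied to a bounded number of eigenvectors in \cite{Osman}. By Weyl's integration formula in dimensions $n$ and $n-k$, the law of $(\lambda_I,V,H')$ given $A$ is
\begin{equation}\label{weyl}
c_{n,k,t}\,e^{-\frac n{4t}\tr(H-A)^2}\prod_{i<i'\in I}|\lambda_i-\lambda_{i'}|\;J\,1_{\Omega_I}\,d\lambda_I\,dV\,dH'.
\end{equation}
Here $\lambda_I$ ranges over increasing $k$-tuples and $J:=\prod_{i\in I}|\det(H'-\lambda_i)|$. The event $\Omega_I$ says that this tuple occupies the positions $I$ when merged with the spectrum of $H'$. The constant does not depend on $I$. Given $\F$, the density of $H'$ is thus proportional to
\begin{equation}\label{cond}
\varrho(H'):=e^{-\frac n{4t}\tr(H'-B)^2}J\,1_{\Omega_I}.
\end{equation}
This function is locally Lipschitz, because $J$ vanishes on the boundary of $\Omega_I$. The factor $J1_{\Omega_I}$ depends on $H'$ only through its spectrum.

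We record two symmetries. The $\epsilon$'s below are independent uniform signs.
\begin{enumerate}
\item[(A)] Let $D:=\sum_\alpha\epsilon_\alpha a_\alpha a_\alpha^T$. The joint law of $(A,H,(u_j))$ is unchanged if $H,u_j$ are replaced by $DHD,Du_j$. This sends $w_l$ to $\pm Dw_l$, and $\EF Z$ to $D(\EF Z)D$.
\item[(B)] Given $\F$, the law of $H'$ is invariant under conjugation by $\sum_l\epsilon_lw_lw_l^T$.
\end{enumerate}
Suppose that a random vector $v$ is sent to $\pm Dv$ by (A). Hoeffding's inequality and Proposition \ref{local}(iv) then give
\begin{equation}\label{deloc}
\|v\|_\infty\prec n^{-1/2}\|v\|.
\end{equation}
This applies to $u_j$, $Au_j$ and $w_l$.

\begin{lemma}[Rare events for one row]\label{row}
Fix $l$. Let $\mathcal R$ consist of $A,\lambda_I,V$ and the entries of $\hat Z$ outside row and column $l$. Let $\mathbf G$ be the law of row $l$ of a GOE matrix of size $n-k$. Let $\mathcal E$ be an event, depending on $\mathcal R$ and on row $l$ of $\hat Z$, whose section at each value of $\mathcal R$ has $\mathbf G$-measure $O(e^{-(k+1)/t})$. Then $\mathcal E$ fails with overwhelming probability.
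\end{lemma}

\begin{proof}
Let $\mathbf M$ be the measure obtained by deleting $1_{\Omega_I}$ from \eqref{weyl}. It is the sum of the laws \eqref{weyl} over all index sets of size $k$. So it dominates $\P$ and has mass $\binom nk$. Under $\mathbf M$, the conditional law of the row given $\mathcal R$ is $J\,d\mathbf G/\|J\|_{L^1(\mathbf G)}$. As a function of the row, $J$ is the absolute value of a polynomial of degree at most $2k$. Gaussian hypercontractivity \cite{OD} gives $\|J\|_{L^4}\le3^k\|J\|_{L^2}$, and hence $\|J\|_{L^2}\le9^k\|J\|_{L^1}$ by H\"older's inequality. By Cauchy--Schwarz, $\mathbf M(\mathcal E)\ll(9n)^ke^{-(k+1)/2t}$. Since $1/t=n^\tau$, the claim follows.
\end{proof}

\medskip\noindent\textbf{Overlaps.}
Next we show that each $w_l$ is spread over the eigenvectors of $H$, even though $w_l$ depends on $H$.

\begin{lemma}[Overlap bound]\label{overlap}
Simultaneously for all $l$ and all non-negative weights $(c_j)_{j\notin I}$,
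$$\sum_{j\notin I}c_j\langle w_l,u_j\rangle^2\prec\frac1n\Big(\sum_jc_j+k\max_jc_j\Big).$$
\end{lemma}

\begin{proof}
Fix $l$ and let $\nu:=\sum_{j\notin I}\langle w_l,u_j\rangle^2\delta_{\lambda_j}$. Let $\mu_1,\ldots,\mu_{n-k-1}$ be the eigenvalues of the minor of $H'$ with row and column $l$ deleted. Let $g$ be the vector $(\hat Z_{ll'})_{l'\ne l}$, written in an eigenbasis of this minor. The Schur complement formula gives
\begin{equation}\label{schur}
\int\frac{d\nu(x)}{x-z}=\Big(b_l+\sqrt{t/n}\,\hat Z_{ll}-z-\frac tn\sum_j\frac{g_j^2}{\mu_j-z}\Big)^{-1}.
\end{equation}
Put $\eta_0:=t^{-8}/n$ and $\mathcal U:=\{E+\ii\eta:|E|\le4,\ \eta_0\le\eta\le10\}$. By Proposition \ref{local} and interlacing, with overwhelming probability the following hold for all $z\in\mathcal U$:
\begin{gather*}
\frac1n\sum_j\frac1{\mu_j-z}+\frac1n\sum_{i\in I}\frac1{\lambda_i-z}=\msc(z)+O(t^3),\\
\frac1n\sum_j\frac1{|\mu_j-z|}\ll\frac{\log n}t,\qquad\frac1{n^2}\sum_j\frac1{|\mu_j-z|^2}\ll t^7.
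\end{gather*}
These are properties of $\mathcal R$ alone. When they hold, let $\mathcal G$ be the set of $g'\in\R^{n-k-1}$ with
$$\|g'\|_\infty\le\log n,\qquad\sup_{z\in\mathcal U}\Big|\frac1n\sum_j\frac{(g_j')^2-1}{\mu_j-z}\Big|\le t^2.$$
By Bernstein's inequality and a net of polynomial size, $\mathcal G$ has standard gaussian measure at least $1/2$. By gaussian concentration, the points at distance more than $\sqrt{2(k+1)/t}$ from $\mathcal G$ have measure at most $e^{-(k+1)/t}$. Lemma \ref{row} shows that, with overwhelming probability, there is $g'\in\mathcal G$ with
$$\|g-g'\|^2+\hat Z_{ll}^2\ll(k+1)/t.$$
The remainder of the argument is deterministic. Define
$$h(E):=\frac{2t^{-4}}n\sum_j\frac{(g_j-g_j')^2}{|\mu_j-E-\ii\eta_0|}+\frac1n\sum_{i\in I}\frac1{|\lambda_i-E-\ii\eta_0|}.$$
Then $\int_{-4}^4h\prec(k+1)/n$. So the open set $\mathcal B:=\{E\in(-4,4):h(E)>t^2\}$ has length $|\mathcal B|\prec(k+1)/n$, and in particular $|\mathcal B|<1$.

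Let $z=E+\ii\eta\in\mathcal U$ with $E\in(-4,4)\setminus\mathcal B$. From the inequality $|g_j^2-(g_j')^2|\le t^4(g_j')^2+2t^{-4}(g_j-g_j')^2$ we get
$$\frac1n\sum_j\frac{g_j^2}{\mu_j-z}=\msc(z)+O(t^2).$$
The parenthesis in \eqref{schur} is therefore
$$b_l-z-t\msc+O(t^3)=b_l+\msc+\msc^{-1}+O(t^3).$$
The distances from $\msc+\msc^{-1}$ to $2$ and $-2$ add up to $2(|\msc|+|\msc|^{-1})$. So its distance from $[-2,2]$ is at least $r+r^{-1}-2=(\frac14+o(1))t^2$. As $|b_l|\le2+n^{-1/2}$, the expression \eqref{schur} is $O(t^{-2})$. Taking imaginary parts,
\begin{equation}\label{mass}
\nu([E-\eta,E+\eta])\ll t^{-2}\eta\qquad(E\in(-4,4)\setminus\mathcal B,\ \eta_0\le\eta\le10).
\end{equation}

Let $L\subset[n]\setminus I$ be non-empty, and put $\mathcal O:=\bigcup_{j\in L}(\lambda_j-\eta_0,\lambda_j+\eta_0)\subset(-3,3)$. Each component of $\mathcal O\cup\mathcal B$ that meets $\mathcal O$ has length at least $\eta_0$, and its endpoints lie in $(-4,4)\setminus\mathcal B$. Applying \eqref{mass} to each such component gives
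$$\sum_{j\in L}\langle w_l,u_j\rangle^2\le\nu(\mathcal O)\ll t^{-2}(|\mathcal O|+|\mathcal B|)\prec\frac{|L|+k}n.$$
The lemma follows by integrating over the level sets of $(c_j)$.
\end{proof}

We note two consequences, which do not involve the set $I$:
\begin{equation}\label{flat}
\langle a_\alpha,u_j\rangle\prec n^{-1/2},\qquad\qquad u_j^TAu_i\prec n^{-1/2}\quad(j\ne i).
\end{equation}
The first is the lemma for the empty index set. For the second, use the index set $\{i\}$, write $u_j^TAu_i=\sum_l\langle u_j,w_l\rangle\langle w_l,Au_i\rangle$, and apply (B) and Hoeffding's inequality. (For bounds of this kind obtained by other methods, see \cite{Ben}, \cite{CEHK}.)

\medskip\noindent\textbf{Conditional moments.}
From now on $k\ge1$. Define
$$\gamma_l:=\EF\hat Z_{ll},\qquad d_l:=\hat Z_{ll}-\gamma_l,\qquad\kappa_{ll'}:=\EF\hat Z_{ll'}^2-1\quad(l\ne l'),\qquad\kappa_{ll}:=-1.$$

\begin{lemma}\label{moments}
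\begin{enumerate}
\item[(i)] There are random variables $\Phi_l\prec k/\sqrt n$ and $\F$-measurable $\theta_l\in[0,2]$ such that
$$\gamma_l=\EF\Phi_l,\qquad\EF d_ld_{l'}=\theta_l\delta_{ll'}+\EF\Phi_ld_{l'}.$$
In particular $\gamma_l\prec k/\sqrt n$.
\item[(ii)] For every $l$, $\sum_{l'}|\kappa_{ll'}|\prec k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We integrate by parts in \eqref{cond}, along a vector field that cancels the singularities of $\nabla\log J$. Put $\chi(x):=\min(1,n\min_{i\in I}|x-\lambda_i|)$, which is $\F$-measurable, and
$$Y(H'):=\chi(H')w_lw_l^T+w_lw_l^T\chi(H').$$
This field is bounded and Lipschitz. For $j,j'\notin I$ write $\chi_j:=\chi(\lambda_j)$ and $\pi_j:=\langle w_l,u_j\rangle^2$, and let $\chi_{jj'}:=(\chi_j-\chi_{j'})/(\lambda_j-\lambda_{j'})$, with $\chi_{jj}:=\chi'(\lambda_j)$. In the eigenbasis of $H'$, the differential of $\chi(H')$ multiplies the $jj'$ entry by $\chi_{jj'}$. So almost everywhere
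\begin{align*}
\operatorname{div}Y&=\sum_j\pi_j\Big(\sum_{j'\ne j}\chi_{jj'}+2\chi_{jj}\Big),\\
Y\cdot\nabla\log\varrho&=\sum_j\pi_j\chi_j\Big(-\frac nt(\lambda_j-b_l)+\sum_{i\in I}\frac2{\lambda_j-\lambda_i}\Big).
\end{align*}
Since $\sum_j\pi_j(\lambda_j-b_l)=\sqrt{t/n}\,\hat Z_{ll}$, these two expressions add up to $\sqrt{n/t}\,(\Phi_l-\hat Z_{ll})$, where $\Phi_l:=\sqrt{n/t}\sum_j\pi_j\Psi_j$ and
$$\Psi_j:=(1-\chi_j)(\lambda_j-b_l)+\frac tn\Big(\sum_{j'\ne j}\chi_{jj'}+2\chi_{jj}+\sum_{i\in I}\frac{2\chi_j}{\lambda_j-\lambda_i}\Big).$$
Also $Y\cdot\nabla d_{l'}=2\sqrt{n/t}\,\delta_{ll'}\sum_j\pi_j\chi_j$. The divergences of $\varrho Y$ and $\varrho d_{l'}Y$ integrate to zero. This gives both identities, with $\theta_l:=2\EF\sum_j\pi_j\chi_j$.

To bound $\Phi_l$, let $I^*\supset I$ be the set of $j\in[n]$ with $\min_{i\in I}|\lambda_j-\lambda_i|\le1/n$, and put $\Delta_{jj'}:=\min(1,(n|\lambda_j-\lambda_{j'}|)^{-1})$. Proposition \ref{local}(iii) gives $|I^*|\prec k$ and $\sum_{j'}\Delta_{jj'}\prec1$. We have $|\chi_{jj'}|\le n\Delta_{jj'}$ and $\chi_j/|\lambda_j-\lambda_i|\le n\Delta_{ji}$, so $\Psi_j\prec1$ for all $j$. If $j\notin I^*$, then $\chi_j=1$, and $\chi_{jj'}=0$ unless $j'\in I^*$. In that case $\Psi_j\ll\sum_{j'\in I^*}\Delta_{jj'}$. It follows that $\sum_j|\Psi_j|\prec k$, and Lemma \ref{overlap} gives $\Phi_l\prec k/\sqrt n$.

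(ii) For $l\ne l'$ use the field $Y(H'):=[w_lw_{l'}^T-w_{l'}w_l^T,H']$. It is divergence free and preserves the spectrum. In the basis $(w_l)$,
$$Y\cdot\nabla\log\varrho=\frac nt(b_l-b_{l'})H'_{ll'},\qquad Y\cdot\nabla H'_{ll'}=H'_{l'l'}-H'_{ll}.$$
Integrating the divergence of $\varrho H'_{ll'}Y$ yields
$$(b_l-b_{l'})\kappa_{ll'}=\sqrt{t/n}\,(\gamma_l-\gamma_{l'})\prec k/n.$$
By Proposition \ref{local}(iii) and interlacing, an interval of length $k/n$ contains $\prec k$ of the $b_{l'}$. So the indices with $|b_l-b_{l'}|>k/n$ contribute $\prec k$. The remaining $l'\ne l$ form an $\F$-measurable set $L$ with $|L|\prec k$. Lemma \ref{row} and the $\chi^2$ tail bound give $\sum_{l'\in L}\hat Z_{ll'}^2\ll|L|+k/t$ with overwhelming probability. Applying $\EF$, these indices also contribute $\prec k$.
\end{proof}

Let $\Gamma:=\EF Z$. The vectors $Zu_i=\sqrt{n/t}\,(\lambda_i-A)u_i$ with $i\in I$ are $\F$-measurable. So by (B),
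$$\Gamma=PZ+ZP-PZP+\sum_l\gamma_lw_lw_l^T.$$
If $x$ is one of the $e_p$ or $a_\alpha$, then \eqref{deloc} and \eqref{flat} give $\|Px\|^2\prec k/n$ and $\|PZx\|^2\prec k$. We also have $\|Z\|\prec\sqrt n$, and the last term of $\Gamma$ has norm $\prec k/\sqrt n\le1$. Hence, for such $x$,
\begin{equation}\label{gamma}
\|\Gamma\|\prec\sqrt n,\qquad\|\Gamma x\|^2\prec k,\qquad x^T\Gamma x\prec k/\sqrt n.
\end{equation}
Together with \eqref{deloc}, this proves the first bound of Proposition \ref{key}.

\medskip\noindent\textbf{Cancellation.}
Fix $p$ and $y$ as in Proposition \ref{key}. Put $\psi_q:=\psi_{pq}$ for $q\ne p$ and $\psi_p:=0$, and define the bilinear form
$$\T(v,v'):=\sum_q\psi_qy_qv_qv'_q.$$

\begin{lemma}\label{cancel}
\begin{enumerate}
\item[(i)] $\sum_q\psi_qy_q\prec1$, and $\T(u_j,u_{j'})\prec1/n$ for all $j,j'$.
\item[(ii)] $\T(w_l,w_{l'})\prec\omega_l+\omega_{l'}$, for some $\omega_l\ge0$ with $\sum_l\omega_l\prec1$.
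\item[(iii)] $\T(\Gamma e_p,\Gamma e_p)\prec k/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply the symmetry (A), which leaves $\psi$ unchanged, and use only the randomness of the signs. A Greek subscript on $y,v,v'$ or $\Gamma$ denotes a coordinate in the basis $(a_\alpha)$. By \eqref{flat}, $y_\alpha\prec n^{-1/2}$.

For an array $c$ of order $d\le5$ that is independent of the signs, we have
\begin{equation}\label{chaos}
\sum_{\alpha_1,\ldots,\alpha_d}c_{\alpha_1\ldots\alpha_d}\,\epsilon_{\alpha_1}\cdots\epsilon_{\alpha_d}\prec\sum_{\mathcal M}\ \sum_{\text{matched}}\Big(\sum_{\text{unmatched}}c^2\Big)^{1/2}.
\end{equation}
Here $\mathcal M$ runs over partial matchings of the $d$ positions, matched positions carry equal indices, and the two inner sums are over the values of the indices. To see this, assign to each tuple a maximal matching of equal indices. Once $\mathcal M$ and the matched values are fixed, what remains is a multilinear form in distinct signs, whose $L^2$ norm is bounded by a constant times the $\ell^2$ norm of its coefficients. Bonami's inequality \cite{OD} then gives \eqref{chaos}.

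Put $s_{\alpha_0\alpha_1\alpha_2}:=\sum_q\psi_qa_{\alpha_0,q}a_{\alpha_1,q}a_{\alpha_2,q}$. By Parseval's identity, Proposition \ref{local}(iv) and \eqref{gamma},
\begin{equation}\label{sums}
\sum_{\alpha_0}s_{\alpha_0\alpha_1\alpha_2}^2\prec\frac1n,\qquad\sum_\beta\Gamma_{\alpha\beta}^2\prec k.
\end{equation}
By symmetry the same holds for the sum over any one index.

(i), (ii) First, $\sum_\alpha\epsilon_\alpha y_\alpha\langle\psi,a_\alpha\rangle\prec n^{-1/2}\|\psi\|\prec1$. Next let $v,v'$ be among the $u_j$ and $w_l$. The array for $\T(v,v')$ is $y_{\alpha_0}v_{\alpha_1}v'_{\alpha_2}s_{\alpha_0\alpha_1\alpha_2}$. The empty matching and the matching $\alpha_1=\alpha_2$ contribute $\prec1/n$, as one sees by summing over $\alpha_0$ first. By Cauchy--Schwarz, the matching $\alpha_0=\alpha_1$ contributes $\prec n^{-1/2}\omega(v')$, where
$$\omega(v')^2:=\sum_{\alpha,\beta}(v'_\beta)^2s_{\alpha\alpha\beta}^2.$$
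Thus $\T(v,v')\prec n^{-1}+n^{-1/2}(\omega(v)+\omega(v'))$. By \eqref{sums}, $\sum_{\alpha,\beta}s_{\alpha\alpha\beta}^2\prec1$. So $\omega(u_j)\prec n^{-1/2}$ by \eqref{flat}, and $\sum_l\omega(w_l)^2\prec1$ by Bessel's inequality. This gives (i), and (ii) with $\omega_l:=n^{-1}+n^{-1/2}\omega(w_l)$.

(iii) Split $\Gamma=\Gamma^{\rm d}+\Gamma^{\rm o}$ into its diagonal and off-diagonal parts in the basis $(a_\alpha)$. The vector $x:=\Gamma^{\rm d}e_p$ is unchanged by (A), and $\|x\|\prec k/\sqrt n$ by \eqref{gamma}. Since $k\le\sqrt n$, \eqref{deloc} gives $\T(x,x)\prec n^{-1/2}k^2/n\le k/n$.

The cross term $\T(x,\Gamma^{\rm o}e_p)$ becomes
$$\sum_{\alpha_0}\sum_{\alpha\ne\beta}\epsilon_{\alpha_0}\epsilon_\alpha\epsilon_\beta\,y_{\alpha_0}\tilde s_{\alpha_0\alpha}\Gamma_{\alpha\beta}a_{\beta,p},\qquad\tilde s_{\alpha_0\alpha}:=\sum_q\psi_qx_qa_{\alpha_0,q}a_{\alpha,q},$$
and $\|\tilde s\|_F\prec\|x\|$. We divide the terms into three groups.
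\begin{itemize}
\item Those with three distinct indices contribute $\prec n^{-1}\sqrt k\,\|x\|$.
\item Those with $\alpha_0=\beta$ form a linear form in the $\epsilon_\alpha$, with coefficients $\prec n^{-1}\sqrt k\,(\sum_\beta\tilde s_{\beta\alpha}^2)^{1/2}$. They obey the same bound.
\item Those with $\alpha_0=\alpha$ equal $\sum_\beta\epsilon_\beta a_{\beta,p}(\Gamma^{\rm o}v)_\beta$, where $v_\alpha:=y_\alpha\tilde s_{\alpha\alpha}$. This is $\prec n^{-1/2}\|\Gamma^{\rm o}\|\|v\|\prec n^{-1/2}\|x\|$.
\end{itemize}
All three are $\prec k/n$.

Finally, the array for $\T(\Gamma^{\rm o}e_p,\Gamma^{\rm o}e_p)$ is
$$y_{\alpha_0}a_{\beta_1,p}a_{\beta_2,p}\cdot s_{\alpha_0\alpha_1\alpha_2}\Gamma^{\rm o}_{\alpha_1\beta_1}\Gamma^{\rm o}_{\alpha_2\beta_2}.$$
The first three factors together are $\prec n^{-3/2}$. So it suffices to show that, for the array formed by the last three, each matching contributes $\prec k\sqrt n$ to \eqref{chaos}. Matchings containing $\alpha_1=\beta_1$ or $\alpha_2=\beta_2$ contribute nothing. For the others we use \eqref{sums} and the symmetry $(\alpha_1,\beta_1)\leftrightarrow(\alpha_2,\beta_2)$.

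\emph{No pair.} Summing over $\beta_1,\beta_2,\alpha_0$ and then over $\alpha_1,\alpha_2$, the sum of squares is $\prec k^2n$.

\emph{One pair.} There are $n$ values of the matched index. For each of them the sum of squares over the other three indices is $\prec k^2/n$, when taken in the following order.
\begin{itemize}
\item If two of the $\alpha$'s are matched: $\beta_1,\beta_2$, then the remaining $\alpha$.
\item If $\beta_1=\beta_2$: $\alpha_0,\alpha_1,\alpha_2$.
\item If $\beta_1=\alpha_2$: $\alpha_0,\alpha_1,\beta_2$.
\item If $\beta_1=\alpha_0$: $\beta_2,\alpha_2,\alpha_1$.
\end{itemize}

\emph{Two pairs.} We may assume that $\alpha_1$ and $\beta_1$ are both matched, necessarily in different pairs. Apply Cauchy--Schwarz in $(\alpha_1,\beta_1)$. The contribution is at most
$$\|\Gamma^{\rm o}\|_F\Big(\sum_{\alpha_0,\alpha_2,\beta_2}s_{\alpha_0\alpha_1\alpha_2}^2\Gamma_{\alpha_2\beta_2}^2\Big)^{1/2},$$
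where $\alpha_1$ stands for its partner among $\alpha_0,\alpha_2,\beta_2$. If the partner is $\beta_2$, sum in the order $\alpha_0,\alpha_2,\beta_2$. Otherwise sum over $\beta_2$ first and over the partner last. In both cases the sum is $\prec k$. Since $\|\Gamma^{\rm o}\|_F\prec\sqrt{nk}$, the proof is complete.
\end{proof}

\medskip\noindent\textbf{Conclusion.}
We have
$$Z-\Gamma=\sum_ld_lw_lw_l^T+\sum_{l<l'}\hat Z_{ll'}(w_lw_{l'}^T+w_{l'}w_l^T).$$
By (B), the variables $\hat Z_{ll'}$ with $l<l'$ are conditionally orthogonal to each other and to all the $d_l$. So for $q\ne p$,
\begin{align*}
\EF(Z_{pq}^2-1)={}&\Gamma_{pq}^2+\big(P_{pq}^2-P_{pp}-Q_{pp}P_{qq}\big)\\
&+\sum_{l,l'}\kappa_{ll'}\big(w_{l,p}^2w_{l',q}^2+w_{l,p}w_{l',p}w_{l,q}w_{l',q}\big)+\EF\Big(\sum_ld_lw_{l,p}w_{l,q}\Big)^2,
\end{align*}
where the second term is $Q_{pp}Q_{qq}+Q_{pq}^2-1$ rewritten. We multiply by $\psi_qy_q$, sum over $q$, and estimate the four terms using Lemma \ref{cancel} and \eqref{deloc}.

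The first gives $\T(\Gamma e_p,\Gamma e_p)\prec k/n$. The second gives
$$\sum_{j,j'\in I}u_{j,p}u_{j',p}\T(u_j,u_{j'})-P_{pp}\sum_q\psi_qy_q-Q_{pp}\sum_{j\in I}\T(u_j,u_j)\prec\frac{k^2}{n^2}+\frac kn.$$
The third is $\prec n^{-1}\sum_{l,l'}|\kappa_{ll'}|(\omega_l+\omega_{l'})\prec k/n$, by Lemma \ref{moments}(ii).

The fourth gives $\EF d^TKd$, where $K_{ll'}:=w_{l,p}w_{l',p}\T(w_l,w_{l'})$ is $\F$-measurable. The form $\T$ is diagonal in the standard basis, with Frobenius norm $\prec1$ and operator norm $\prec n^{-1/2}$. Hence
$$\|K\|_F\prec n^{-1},\qquad\|K\|\prec n^{-3/2},\qquad\sum_l|K_{ll}|\prec n^{-1},$$
the last by Lemma \ref{cancel}(ii). For any $\F$-measurable matrix $K'$, Lemma \ref{moments}(i) gives
$$\EF d^TK'd=\sum_l\theta_lK'_{ll}+\EF\Phi^TK'd,\qquad\text{and}\qquad\EF\|\Phi\|^2\prec k^2.$$
Put $\Sigma^2:=\EF\|Kd\|^2$. Taking $K'=K^2$ we get $\Sigma^2\prec n^{-2}+kn^{-3/2}\Sigma$. Since $k\le\sqrt n$, this forces $\Sigma\prec1/n$. Taking $K'=K$ we then get $\EF d^TKd\prec n^{-1}+k\Sigma\prec k/n$.

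This proves Proposition \ref{key}, and with it Theorem \ref{fisher}. \qed

\section{Proof of Theorem \ref{coupling}}

The argument rests on a general criterion for gaussian approximation in the maximum norm. Its proof combines two known devices: converting a Stein kernel into a score by gaussian smoothing, as in \cite{LNP}, and driving two Langevin diffusions by the same noise.

\begin{proposition}[Coupling criterion]\label{stein}
Let $X$ be a bounded random vector in $\R^d$. Let $T$ be a random $d\times d$ matrix and $R$ a random vector, both integrable, such that
$$\E\,XF(X)=\E\big(T\nabla F(X)+RF(X)\big)$$
for all smooth $F:\R^d\to\R$. Let $\Delta$ be the largest Euclidean norm of a row of $T-1$. For every $s>0$, one can couple $X$ with a standard gaussian vector $G$ so that
$$\E\|X-G\|_\infty\ll\E\|R\|_\infty+\sqrt{\log2d}\,\big(s+s^{-1}\E\Delta\big).$$
\end{proposition}

\begin{proof}
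Call the right side $\mathcal E$. Let $g$ be an independent standard gaussian vector, and let $f$ be the density of $Y:=X+sg$. The hypothesis and integration by parts in $g$ give
$$\E\nabla F(Y)=\E\big(X-R-s^{-1}(T-1)g\big)F(Y)$$
for smooth compactly supported $F$. Thus $\nabla\log f(y)=-y+b(y)$, where
$$b(Y)=\E\big(sg+R+s^{-1}(T-1)g\,\big|\,Y\big).$$
The usual bound on the maximum of $d$ gaussians gives $\E\|b(Y)\|_\infty\ll\mathcal E$ and $\E\|X-Y\|_\infty\ll\mathcal E$.

Since $X$ is bounded, $\nabla\log f$ is globally Lipschitz. Solve
$$dY_v=(-Y_v+b(Y_v))\,dv+\sqrt2\,dB_v,\qquad dG_v=-G_v\,dv+\sqrt2\,dB_v$$
with a common Brownian motion, starting from the laws of $Y$ and $G$. Each process is stationary, and
$$Y_v-G_v=e^{-v}(Y_0-G_0)+\int_0^ve^{-(v-v')}b(Y_{v'})\,dv'.$$
So $\E\|Y_v-G_v\|_\infty\ll\mathcal E$ for large $v$. Glue this coupling to that of $X$ and $Y$.
\end{proof}

By Lemma \ref{heat} we may replace $M_n$ by a $\tau$-divisible $H$, with $\tau$ small depending on $\eps$. Now $k$ may exceed $\sqrt n$. From the previous section we use only Proposition \ref{local}, \eqref{deloc} and \eqref{flat}, none of which restricts $k$. Put
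$$X_{ip}:=\sqrt n\,u_{i,p}\quad(i\in I,\ p\in S),\qquad\eta:=(k/n)^{1/4}\in[n^{-1/4},n^{-\eps/4}].$$

We rotate each $u_i$, $i\in I$, against many nearby eigenvectors outside $I$. That such rotations act on average like an Ornstein--Uhlenbeck process is also the idea behind the dynamical argument of \cite{BL}. Here it takes the form of a static identity.

Given $A$ and the spectrum of $H$, the basis $(u_1,\ldots,u_n)$ has density proportional to $\exp(\frac n{2t}\sum_j\lambda_ju_j^TAu_j)$ with respect to Haar measure. For $i\in I$ and $j\notin I$, integrate $u_{j,p}F(X)$ by parts along the rotation $\dot u_i=u_j$, $\dot u_j=-u_i$. This gives
\begin{equation}\label{rot}
\E\,u_{i,p}F=\E\Big(\sqrt n\sum_{q\in S}u_{j,p}u_{j,q}\,\partial_{iq}F+\frac nt(\lambda_i-\lambda_j)(u_j^TAu_i)u_{j,p}F\Big).
\end{equation}
The identity holds conditionally on the spectrum, so we may average it with weights that depend on the eigenvalues. Let
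$$c_{ij}:=\frac{\eta}{(\lambda_i-\lambda_j)^2+\eta^2},\qquad\bar c_i:=\frac1n\sum_{j\notin I}c_{ij}.$$
Multiply \eqref{rot} by $c_{ij}/(\sqrt n\,\bar c_i)$ and sum over $j\notin I$. We obtain the hypothesis of Proposition \ref{stein} with $d=k^2$. The matrix $T$ is block diagonal, with one block $T^{(i)}$ for each $i\in I$, and
$$T^{(i)}_{pq}=\frac1{\bar c_i}\sum_{j\notin I}c_{ij}u_{j,p}u_{j,q},\qquad R_{ip}=\frac{\sqrt n}{t\,\bar c_i}\sum_{j\notin I}c_{ij}(\lambda_i-\lambda_j)(u_j^TAu_i)u_{j,p}.$$

Let $z_i:=\lambda_i+\ii\eta$. With overwhelming probability $|\lambda_i|\le2r+\eta$, and then $\Im\msc(z_i)\gg\sqrt\eta$. Proposition \ref{local}(i) gives
$$\bar c_i-\Im\msc(z_i)\prec(n\eta)^{-1/2}+\frac k{n\eta}\ll\eta^{3/2}.$$
So $\bar c_i\gg\sqrt\eta$ with overwhelming probability, if $\tau$ is small. The matrix $\bar c_iT^{(i)}$ is the $S\times S$ block of
$$\Im(H-z_i)^{-1}-\sum_{j\in I}c_{ij}u_ju_j^T.$$
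Row $p$ of the subtracted matrix has norm at most $\eta^{-1}\|Pe_p\|\prec\eta^{-1}\sqrt{k/n}=\eta$. Using Proposition \ref{local}(i) again,
$$\Delta\prec\eta^{-1/2}\Big(\sqrt{\frac k{n\eta}}+\eta^{3/2}+\eta\Big)\ll\eta^{1/2}.$$

The vector $\sum_{j\notin I}c_{ij}(\lambda_i-\lambda_j)(u_j^TAu_i)u_j$ is multiplied by $D$ under the symmetry (A). By \eqref{flat} and the inequality $c_{ij}(\lambda_i-\lambda_j)^2\le\eta$, its squared norm is $\prec\eta\bar c_i$. Hence \eqref{deloc} gives
$$R_{ip}\prec(\eta/\bar c_i)^{1/2}\prec\eta^{1/4}.$$
The weights $c_{ij}/(n\bar c_i)$ sum to one, so $T$ and $R$ have polynomially bounded moments and these estimates hold in expectation too. Proposition \ref{stein} with $s=\eta^{1/4}$ gives a coupling with
$$\E\|\sqrt nV_{S,I}-G_{S,I}\|_\infty\le t^{-C}(k/n)^{1/16}\le n^{-\eps/20}$$
for small $\tau$. Markov's inequality completes the proof. \qed

\section{Proof of Theorem \ref{rough}}

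We need the following case of the four moment theorem for eigenvectors.

\begin{theorem}[{\cite[Theorem 8]{TV}}]\label{four}
There are absolute constants $C_0,\delta_0>0$ and $0<c_0<1$ for which the following holds. Let $M_n,M_n'$ be Wigner matrices obeying Condition \condone\ with constant $C_0$, whose moments agree up to order four off the diagonal and order two on it. Let $Y(M)$ be a list of $d\le n^{\delta_0}$ quantities of the form $nu_{i,p}(M)u_{i,q}(M)$. If $F:\R^d\to\R$ is smooth with $|\nabla^jF|\le n^{c_0}$ for $0\le j\le5$, then
$$|\E F(Y(M_n))-\E F(Y(M_n'))|\le n^{-c_0}.$$
\end{theorem}

We first construct a smooth $M_n'$ that matches $M_n$. On the diagonal we use $N(0,\sigma^2)$. For an off-diagonal entry $\xi$ and a small constant $s>0$, put
$$m_3:=(1-s)^{-3/2}\E\xi^3,\qquad m_4:=3+(1-s)^{-2}(\E\xi^4-3),\qquad v:=m_4-m_3^2.$$
By \eqref{nondeg} and Condition \condone, a single choice of $s$ ensures $v\ge1$ for all entries. Let $\omega$ be $0$ with probability $1-1/v$. Otherwise let it follow the centered law supported on the two roots of $x^2-m_3x-v$. Then $\omega$ is uniformly bounded and has moments $0,1,m_3,m_4$. With $g$ an independent standard gaussian, $\xi':=\sqrt{1-s}\,\omega+\sqrt s\,g$ has the same first four moments as $\xi$. Its potential $U$ differs from $x^2/2s$ by a function whose derivatives of each positive order are uniformly bounded. So $M_n'$ obeys Condition \conds.

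Let $Y,Y'\in\R^{k^3}$ list the quantities $nu_{i,p}u_{i,q}$, with $i\in I$ and $p,q\in S$, for $M_n$ and $M_n'$. Let $F:\R^{k^3}\to[0,1]$ be $1$-Lipschitz. Convolving $F$ with a gaussian of standard deviation $n^{-c_0/10}$ changes it by at most $k^{3/2}n^{-c_0/10}$, and makes its first five derivatives $O(k^{O(1)}n^{2c_0/5})$. If $\delta$ is small, Theorem \ref{four} therefore gives
$$|\E F(Y)-\E F(Y')|\le n^{-c_0/20}.$$
By Kantorovich duality for the metric $\min(1,\|\cdot\|)$ and Markov's inequality, there is a coupling in which $\|Y-Y'\|\le n^{-c_0/40}$ with probability at least $1-n^{-c_0/40}$.

Any two vectors $x,x'$ satisfy $\|x-x'\|\,\|x+x'\|\le\sqrt2\,\|xx^T-x'(x')^T\|_F$. So on this event each column of $\sqrt nV_{S,I}(M_n)$ is within $2n^{-c_0/80}$ of the corresponding column for $M_n'$, up to sign. Given $Y$, the signs of the columns are independent and uniform, and likewise given $Y'$. We may therefore couple them to agree.

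Finally, apply Theorem \ref{coupling} to $M_n'$ with $\eps=1/2$ and glue the two couplings. We obtain $\|\sqrt nV_{S,I}(M_n)-G_{S,I}\|_\infty\le3n^{-c_0/80}$ with probability $1-O(n^{-c_0/80})$. This proves Theorem \ref{rough} for sufficiently small $\delta$. \qed

\begin{thebibliography}{99}

\bibitem{AGZ} G. Anderson, A. Guionnet, O. Zeitouni, \emph{An introduction to random matrices}, Cambridge University Press, 2010.

\bibitem{BBS} Z. Bao, T. Bucht, K. Schnelli, \emph{Order statistics for edge eigenvectors of Wigner matrices}, arXiv:2606.17425.

\bibitem{Ben} L. Benigni, \emph{Eigenvectors distribution and quantum unique ergodicity for deformed Wigner ensemble}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020).

\bibitem{BL} L. Benigni, P. Lopatto, \emph{Quantitative eigenvector universality for generalized Wigner matrices}, arXiv:2606.06419.

\bibitem{BEKYY} A. Bloemendal, L. Erd\H{o}s, A. Knowles, H.-T. Yau, J. Yin, \emph{Isotropic local laws for sample covariance and generalized Wigner matrices}, Electron. J. Probab. \textbf{19} (2014).

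\bibitem{BY} P. Bourgade, H.-T. Yau, \emph{The eigenvector moment flow and local quantum unique ergodicity}, Comm. Math. Phys. \textbf{350} (2017).

\bibitem{CEHK} G. Cipolloni, L. Erd\H{o}s, J. Henheik, O. Kolupaiev, \emph{Gaussian fluctuations in the equipartition principle for Wigner matrices}, Forum Math. Sigma \textbf{11} (2023).

\bibitem{EPRSY} L. Erd\H{o}s, S. P\'ech\'e, J. Ram\'irez, B. Schlein, H.-T. Yau, \emph{Bulk universality for Wigner matrices}, Comm. Pure Appl. Math. \textbf{63} (2010).

\bibitem{EYY} L. Erd\H{o}s, H.-T. Yau, J. Yin, \emph{Rigidity of eigenvalues of generalized Wigner matrices}, Adv. Math. \textbf{229} (2012), 1435--1515.

\bibitem{Jiang} T. Jiang, \emph{How many entries of a typical orthogonal matrix can be approximated by independent normals?}, Ann. Probab. \textbf{34} (2006).

\bibitem{JM} T. Jiang, Y. Ma, \emph{Distances between random orthogonal matrices and independent normals}, Trans. Amer. Math. Soc. \textbf{372} (2019).

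\bibitem{KY} A. Knowles, J. Yin, \emph{Eigenvector distribution of Wigner matrices}, Probab. Theory Related Fields \textbf{155} (2013).

\bibitem{LNP} M. Ledoux, I. Nourdin, G. Peccati, \emph{Stein's method, logarithmic Sobolev and transport inequalities}, Geom. Funct. Anal. \textbf{25} (2015).

\bibitem{MY} J. Marcinek, H.-T. Yau, \emph{High dimensional normality of noisy eigenvectors}, Comm. Math. Phys. \textbf{395} (2022).

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014, Chapters 9 and 11.

\bibitem{Osman} M. Osman, \emph{Precise delocalisation and Gumbel laws for eigenvectors of Wigner matrices}, arXiv:2609.11630.

\bibitem{Stewart} K. Stewart, \emph{Total variation approximation of random orthogonal matrices by Gaussian matrices}, J. Theoret. Probab. \textbf{33} (2020).

\bibitem{TV} T. Tao, V. Vu, \emph{Random matrices: Universal properties of eigenvectors}, Random Matrices Theory Appl. \textbf{1} (2012); arXiv:1103.2801.

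\end{thebibliography}

\end{document}
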